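\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[3D DKG in the charge class]{Global existence and scattering for the 3D Dirac-Klein-Gordon system in the charge class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the Dirac-Klein-Gordon system in $\R^{1+3}$ with small data in the critical space $L^2\times H^{1/2}\times H^{-1/2}$, for all positive masses, resonant or not. When both masses vanish, the same holds in the scale invariant space. No angular regularity, Besov summability or spatial decay is assumed. For arbitrary masses we also prove local well-posedness for large data in the critical space.
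\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the Dirac-Klein-Gordon (DKG) system in three space dimensions at the regularity of its conserved charge. It couples a spinor field $\psi:\R^{1+3}\to\C^4$ to a scalar field $\phi:\R^{1+3}\to\R$:
\begin{equation}\label{DKG}
\left\{\begin{array}{l}
(-i\gamma^\mu\p_\mu+M)\psi=\phi\psi,\\
(-\square+m^2)\phi=\psi^\dagger\gamma^0\psi,
\end{array}\right.
\qquad \square=-\p_t^2+\Delta,\quad M,m\ge0 .
\end{equation}
The $\gamma^\mu$ are the Dirac matrices. Thus $\beta=\gamma^0$ and $\alpha^j=\gamma^0\gamma^j$ are Hermitian, anticommute, and square to the identity. With $D=-i\nabla$ and $H=\alpha\cdot D+M\beta$, the first equation reads $(-i\p_t+H)\psi=\phi\beta\psi$.

The charge $\|\psi(t)\|_{L^2}^2$ is conserved. The scaling
\begin{equation}\label{scaling}
\psi\mapsto L^{-3/2}\psi(t/L,x/L),\qquad \phi\mapsto L^{-1}\phi(t/L,x/L)
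\end{equation}
divides the masses by $L$ and preserves the charge. The critical space for $(\psi,\phi,\p_t\phi)$ is therefore the \emph{charge class}
\[
\DD=L^2\times H^{1/2}\times H^{-1/2}.
\]
For the global problem with $M=m=0$ we take instead $\DD=L^2\times\dot H^{1/2}\times\dot H^{-1/2}$. In both cases $\DD^s=(1-\Delta)^{-s/2}\DD$.

\subsection{Previous results}
D'Ancona, Foschi and Selberg \cite{DFS} found the complete null structure of \eqref{DKG} and proved local well-posedness in $\DD^s$ for every $s>0$. They left open the case $s=0$, which is still listed as open in the recent paper \cite{Borges}.

The first critical result is due to Wang \cite{Wang}. For $2M>m>0$ or $M=m=0$, he proved global well-posedness and scattering for small data with one angular derivative in the Besov space $\dot B^0_{2,1}\times\dot B^{1/2}_{2,1}\times\dot B^{-1/2}_{2,1}$. Bejenaru and Herr \cite{BH} treated small data in $\DD^s$ without angular regularity, for $s>0$ and $2M>m>0$. Candy and Herr \cite{CH1} treated small data with $\sigma$ angular derivatives in $\DD$, where $\sigma>0$ if $2M\ge m>0$ and $\sigma>7/30$ if $m>2M>0$. In \cite{CH2} they lowered this to $\sigma>0$ for all positive masses. For smooth, spatially localized data we refer to \cite{Borges} and the references there.

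\subsection{Statement of the main result}
We remove the angular regularity altogether, in all of the above mass regimes.

\begin{theorem}\label{main}
Let $M,m>0$ or $M=m=0$. There are $\epsilon_0,C>0$ such that, for all data with $\|(\psi_0,\phi_0,\phi_1)\|_{\DD}<\epsilon_0$, the system \eqref{DKG} has a global solution $(\psi,\phi,\p_t\phi)\in C(\R;\DD)$ with
\[
\sup_{t\in\R}\|(\psi,\phi,\p_t\phi)(t)\|_{\DD}\le C\|(\psi_0,\phi_0,\phi_1)\|_{\DD}.
\]
The solution map is real analytic into $L^\infty(\R;\DD)$. If the data also lie in $\DD^s$, $s>0$, then the solution is bounded and continuous in $\DD^s$. For $s\ge2$ it is the only solution in $C(\R;\DD^s)$, so the solution map is the unique continuous extension of the classical one.
\end{theorem}

\begin{theorem}\label{scattering}
For each solution of Theorem \ref{main} there are unique solutions $(\psi^\pm,\phi^\pm)$ of the linear system such that
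\[
\lim_{t\to\pm\infty}\|(\psi-\psi^\pm,\phi-\phi^\pm,\p_t\phi-\p_t\phi^\pm)(t)\|_{\DD}=0 .
\]
The maps sending $(\psi_0,\phi_0,\phi_1)$ to the data of $(\psi^\pm,\phi^\pm)$ are analytic diffeomorphisms near the origin of $\DD$.
\end{theorem}

The same estimates settle the endpoint of \cite{DFS}.

\begin{theorem}\label{local}
Let $M,m\ge0$ be arbitrary and $\DD=L^2\times H^{1/2}\times H^{-1/2}$. Every point of $\DD$ has a neighbourhood on which, for some $T>0$, \eqref{DKG} has a real analytic solution map into $(C\cap L^\infty)((-T,T);\DD)$. This map preserves $\DD^s$ for $s>0$ and is the unique continuous extension of the classical one.
\end{theorem}

The global theorems do not cover the cases in which exactly one mass vanishes. For $M>0=m$ linear scattering is not to be expected, since small localized solutions undergo modified scattering \cite{Borges}. For $M=0<m$ we obtain only Theorem \ref{local}, and the global problem in $\DD$ remains open.

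\subsubsection{Overview of the main difficulties}
There are three obstacles. The following description is heuristic and is not used in the proofs.

First, at each interaction angle the gain from the null structure exactly balances the loss from the modulation. As explained in \cite{Wang}, this produces a logarithmic divergence, and angular regularity has so far been the way to remove it.

The second obstacle is the High $\times$ High interaction with Dirac output. Take two free waves whose momenta fill a box of size $\lambda\times1\times1$. For $1\ll\mu\ll\lambda$, the part of the first iterate at frequency $\mu$ has size $(\mu/\lambda)^{1/2}$ and oscillates $\lambda/\mu$ times. Each $\mu$ thus contributes a quadratic variation of size one, and there is no gain with which to sum over $\mu$.

Third, for $m>2M$ there are true resonances. Resonant waves with momenta in plates of size $r\times r\times r^2$ interact with a strength independent of $r$, so the problem is critical even at bounded frequency. The three normals are linearly dependent, so the transversality needed for trilinear restriction estimates (see \cite{BBC}) fails.

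\subsubsection{Strategy of proof}
We use the $p$-variation spaces of Koch and Tataru \cite{KoT,HHK}, but with $p>2$. In the sum over angles we use that a wave concentrated in a much smaller cap interacts weakly. This gives summability over caps of all sizes, in the spirit of the refined Strichartz estimates of \cite{MVV}.

For $p>2$ the bilinear estimates do not close by themselves. We add a quadrilinear estimate for the second iterate, an idea that comes from rough path theory \cite{Lyons,Gub1,Gub2}. In this estimate the two half-wave components of the low frequency spinor cancel each other, which removes the second obstacle. Cancellations that appear only in the second iterate are familiar from the Maxwell-Klein-Gordon system \cite{MS}.

The resonances are handled by an endpoint estimate for three waves. We derive it from H\"ormander's theorem on oscillatory integrals and almost orthogonality in time.

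\subsection{Outline}
Section \ref{sec:not} reformulates the system. Sections \ref{sec:null} and \ref{sec:fs} collect the null structure, the estimates for free waves and the function spaces. Section \ref{sec:dec} decomposes the nonlinearity. Section \ref{sec:proof} proves the theorems, up to an estimate that is needed only when $m\ge2M>0$ and is proved in Section \ref{sec:res}.

\section{Notations and Preliminaries}\label{sec:not}

Except in the proof of Theorem \ref{local}, the masses are as in Theorem \ref{main}. We put $\mm=1$ if they are positive and $\mm=0$ if they vanish. Implicit constants may depend on the masses and on $\epsilon$, an arbitrarily small positive number. We write $\langle\xi\rangle_m=(m^2+|\xi|^2)^{1/2}$ and $D_t=-i\p_t$.

Let $\HH=L^2(\R^3;\C)\times L^2(\R^3;\C^4)$, with norm $\|\cdot\|$. For $u,v:\R\to\HH$ put
\[
\|u\|_q=\|u\|_{L^q(\R;\HH)},\qquad\langle u,v\rangle=\re\int(u(t),v(t))_\HH\,dt,\qquad \p_t^{-1}u=\int_{-\infty}^tu .
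\]
The \emph{time frequencies} of $u$ are those of this $\HH$-valued function. We identify $\DD$ with $\HH$ and remove the linear flow by setting
\[
w(t)=(e^{it\langle D\rangle_m}z,\,e^{itH}\psi),\qquad z=2^{-1/2}\big(\langle D\rangle_m^{1/2}\phi+i\langle D\rangle_m^{-1/2}\p_t\phi\big).
\]
For $u=(u^{(0)},u^{(1)})$ let $\phi_u=\sqrt2\re\langle D\rangle_m^{-1/2}e^{-it\langle D\rangle_m}u^{(0)}$ and $\psi_u=e^{-itH}u^{(1)}$. Consider the real trilinear form
\[
\Lambda(u_0,u_1,u_2)=\re\int\phi_{u_0}\,\psi_{u_1}^\dagger\beta\psi_{u_2}\,dx\,dt .
\]
For $j=0,1,2$ define $\NN_j$, a bilinear function of the other two arguments, by $\Lambda=\langle u_j,\NN_j\rangle$. Then \eqref{DKG} becomes
\begin{equation}\label{duhamel}
w(t)=w_0+\frac i2\sum_{j=0}^2\int_0^t\NN_j(w,w)\,dt'.
\end{equation}
By H\"older's inequality and Sobolev embedding, at each fixed time
\begin{equation}\label{crude}
\|\NN_j(u,v)\|_{H^{-2}}\lesssim\|u\|\|v\|,\qquad \|\NN_j(u,v)\|+\|\NN_j(v,u)\|\lesssim\|u\|\|v\|_{H^2}.
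\end{equation}

We call $\phi_{u_0},\psi_{u_1}^\dagger,\psi_{u_2}$ the \emph{legs} $0,1,2$. Their masses are $m_0=m$ and $m_1=m_2=M$. Each leg is a sum of two \emph{half-waves}, that is, superpositions of
\[
e^{is_j(x\cdot\eta_j-tE_j)},\qquad s_j=\pm1,\quad E_j=\langle\eta_j\rangle_{m_j}.
\]
The half-waves are \emph{free} when $u_j$ is constant. We call $s_j$ the sign, $\eta_j$ the momentum, $\hat\eta_j=\eta_j/|\eta_j|$ the direction and $\vv_j=\eta_j/E_j$ the velocity. In $\Lambda$ we have $\sum s_j\eta_j=0$, and the time oscillation is governed by
\[
\Omega=s_0E_0+s_1E_1+s_2E_2 .
\]

\section{Null Structure and Strichartz estimates}\label{sec:null}

We use the null structure of \cite{DFS,BH} in the following form. For $\omega=(\omega',\omega_4)\in\mathbb S^3$ let $\Pi(\omega)=\frac12(I+\alpha\cdot\omega'+\beta\omega_4)$. This is an orthogonal projection with $\Pi(-\omega)\Pi(\omega)=0$. Put $\omega_j=(\eta_j,s_jM)/E_j$ for $j=1,2$. The Fourier coefficients of $\psi_{u_2}$ lie in the range of $\Pi(\omega_2)$, and those of $\beta\psi_{u_1}$ lie in the range of $\Pi(-\omega_1)$. Hence the symbol of $\Lambda$ is a constant times $E_0^{-1/2}\Pi(-\omega_1)\Pi(\omega_2)$. For any fixed $\omega_*\in\mathbb S^3$,
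\begin{equation}\label{null}
\Pi(-\omega_1)\Pi(\omega_2)=[\Pi(-\omega_1)-\Pi(-\omega_*)]\Pi(\omega_2)+\Pi(-\omega_*)[\Pi(\omega_2)-\Pi(\omega_*)].
\end{equation}
So if $\omega_1,\omega_2$ stay within $\vartheta$ of $\omega_*$, we gain a factor $\vartheta$ at the cost of applying bounded Fourier multipliers to the two legs separately.

For a unit vector $e\in\R^3$ let $\pi_\pm=\frac12(I\pm\alpha\cdot e)$. Since $\Pi(\omega)\alpha\Pi(\omega)=\omega'\Pi(\omega)$, a Fourier coefficient $\hat\psi$ of a Dirac half-wave with velocity $\vv$ satisfies
\begin{equation}\label{pol}
|\pi_-\hat\psi|^2=\tfrac12(1-\vv\cdot e)|\hat\psi|^2 .
\end{equation}

The next estimates are standard, see \cite{FK,KlT}. We recall the proof to show that they are uniform in the masses.

\begin{lemma}\label{bil}
Let $U,U'$ be free half-waves of any signs and masses, with data of $L^2$ norm one and momenta in sets $A,A'$.
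\begin{enumerate}
\item[(i)] $\|UU'\|_{L^2_{t,x}}^2\lesssim\sup_{A\times A'}EE'\min(1,\diam A/|\eta+\eta'|)$.
\item[(ii)] Suppose $|(\vv-\vv')\cdot n|\ge\vartheta$ on $A\times A'$ for a unit vector $n$, and the projection of $A$ along $n$ has area at most $S$. Then $\|UU'\|_{L^2_{t,x}}^2\lesssim S/\vartheta$.
\item[(iii)] If $U$ has mass $m$, then $\|\langle D\rangle_m^{-1/2}U\|_{L^4_{t,x}}\lesssim1$.
\end{enumerate}
A bounded symbol may be inserted in the products in (i) and (ii).
\end{lemma}

\begin{proof}
A symbol is removed by taking absolute values on the Fourier side. After a conjugation we may assume that the signs agree. By Plancherel and Cauchy-Schwarz it suffices to bound the integral of $\delta(\tau-E(\eta)-E'(\xi-\eta))$ over $A\cap(\xi-A')$.

In bipolar coordinates $d\eta=2\pi|\xi|^{-1}EE'\,dE\,dE'$. On $E+E'=\tau$, the quantity $|\eta|-|\xi-\eta|\in[-|\xi|,|\xi|]$ increases with $E$ at a rate at least $2$. So $E$ ranges over a set of measure at most $\min(|\xi|,\diam A)$. This gives (i), and with the weight $(EE')^{-1}$ it gives (iii). For (ii), note that on lines parallel to $n$ the function $E+E'$ is convex, with derivative $(\vv-\vv')\cdot n$.
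\end{proof}

\section{Function Spaces}\label{sec:fs}

For $1\le q<\infty$, let $V^q$ be the Banach space of right continuous $u:\R\to\HH$ with
\[
\|u\|_{V^q}=\|u\|_\infty+\sup_{t_0<t_1<\cdots}\Big(\sum_k\|u(t_k)-u(t_{k-1})\|^q\Big)^{1/q}<\infty .
\]
Functions of finite $q$-variation have one-sided limits everywhere, including at $\pm\infty$.

A \emph{step function} is a finite sum $u=\sum_I\one_If_I$ over disjoint bounded intervals $I=[t,t')$. We put $[u]_q=(\sum_I\|f_I\|^q)^{1/q}$, so that $\|u\|_{V^q}\lesssim[u]_q$. We call $u$ an \emph{$N$-step function} if there are at most $N$ intervals and $\|f_I\|\le1$ for all $I$. By \cite[Lemma 6.4]{KoT} and \cite[Proposition 2.5]{HHK}, if $\|u\|_{V^q}\le1$ and $u$ is supported in a bounded interval, then
\begin{equation}\label{atoms}
u=C\sum_{n\ge0}2^{-n}u_n,
\end{equation}
where the $u_n$ are $C2^{nq}$-step functions supported in the same interval.

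Let $Q_d$ be the multiplier in time with symbol $\varrho(\tau/d)$. Here $\varrho$ is smooth, real and even, equals one on $[-\frac12,\frac12]$, and is supported in $[-1,1]$. Thus $Q_du$ is an integral of time translates of $u$ against a kernel of bounded $L^1$ norm.

\begin{lemma}\label{V}
\begin{enumerate}
\item[(i)] Suppose a multilinear form is continuous under bounded $L^1$ convergence and is at most $A\prod N_j^{1/r_j}$ in modulus on $N_j$-step functions. If $q_j<r_j$, then it is $O(A\prod\|u_j\|_{V^{q_j}})$ for integrable $u_j$.
\item[(ii)] Let $P_\nu$ be spatial multipliers with $\sum_\nu\|P_\nu f\|^2\lesssim\|f\|^2$. If $q<r\le3$, then $\sum_\nu\|P_\nu u\|_{V^r}^3\lesssim\|u\|_{V^q}^3$.
\item[(iii)] For $F\in L^1$ and $q>1$, $\|\p_t^{-1}F\|_{V^q}\lesssim\sup\{|\langle g,F\rangle|:[g]_{q'}\le1\}$.
\item[(iv)] $\|(1-Q_d)u\|_q\lesssim d^{-1/q}\|u\|_{V^q}$ and $\|u\|_{V^2}^2\lesssim d\|u\|_2^2+d^{-1}\|\p_tu\|_2^2$.
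\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{atoms} after truncation in time. So does (ii), because Minkowski's inequality gives $\sum_\nu[P_\nu u]_r^3\lesssim[u]_r^3$. Part (iii) is duality in $\ell^q(\HH)$. The first bound in (iv) follows from $\|u(\cdot+h)-u\|_q^q\le|h|\|u\|_{V^q}^q$. For the second, estimate an increment by Cauchy-Schwarz if its interval is shorter than $1/d$, and by the Sobolev inequality on that interval otherwise.
\end{proof}

\section{Bilinear Decomposition and Angular Decomposition}\label{sec:dec}

Let $P_\lambda$, with $\lambda\in2^{\mathbb Z}$ and $\lambda\ge\mm$, be a smooth spatial Littlewood-Paley decomposition. In the massive case $P_1$ contains all low frequencies. For $\kk=(\lambda_0,\lambda_1,\lambda_2)$, we obtain $\Lambda_\kk$ and $\NN_{\kk,j}$ by applying these projections to the three legs. They vanish unless the two largest frequencies are comparable. We always write
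\[
\mu=\min_j\lambda_j,\qquad\lambda=\max_j\lambda_j,\qquad R=\lambda/\mu .
\]
For each choice of signs we now split $\Lambda_\kk$ into \emph{blocks} $\sigma$, with forms $\Lambda_\sigma$ and operators $\NN_{\sigma,j}$. A block has an angle $\theta$, a modulation $d$, and a labelling $a,b,c$ of the legs with $\lambda_a\sim\mu$ and $\lambda_b\sim\lambda_c\sim\lambda$. Below, $C_1,C_0,R_0$ are large constants, and $c_0$ is a small constant chosen last.

\emph{Elliptic blocks.} Suppose that all signs agree, or that the leg whose sign differs from the other two has $\lambda_j\le\lambda/C_1$. Then $|\Omega|\sim\lambda$. We use a single block, with $\theta=1$, $d=c_0\lambda$ and $\lambda_a=\mu$. The legs $b,c$ have equal signs.

\emph{Hyperbolic blocks.} Otherwise label the legs so that $s_a=s_b=-s_c$ and $\lambda_a\le\lambda_b$. Then $\eta_c=\eta_a+\eta_b$, and (compare \cite{BH,CH1})
\begin{equation}\label{Omega}
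|\Omega|=\frac{\big|\Gamma+2|\eta_a||\eta_b|(1-\cos\angle(\eta_a,\eta_b))\big|}{E_a+E_b+E_c},
\end{equation}
where $\Gamma=m_a^2+m_b^2-m_c^2+2(E_aE_b-|\eta_a||\eta_b|)$. In the massless case $\Gamma=0$. In the massive case
\[
m_am_b\le E_aE_b-|\eta_a||\eta_b|=\frac{m_a^2m_b^2+m_a^2|\eta_b|^2+m_b^2|\eta_a|^2}{E_aE_b+|\eta_a||\eta_b|}\sim R .
\]
So $|\Gamma|\lesssim R$. Moreover $\Gamma\gtrsim R$, unless $c=0$, $m\ge2M$ and $R\le R_0$.

We make a Whitney decomposition in the angle, as in \cite{TVV}. Project the dyadic squares of side $\theta\le2^{-10}$ on the faces of $[-1,1]^3$ radially to $\mathbb S^2$. This gives nested \emph{caps} $\kappa$ of size $\theta$, with centres $e_\kappa$ and four children each. In the massive case we stop at the first generation with $\theta\le C_0/\mu$, and call it \emph{terminal}.

Let $\varphi_\kappa$ be a bump function at scale $\theta$ that equals one within $10\theta$ of $e_\kappa$ and vanishes beyond $20\theta$. Let $\varphi^+_\kappa$ be the function attached to the parent of $\kappa$, with $\varphi_\kappa^+=1$ in the first generation. The block of $\kappa$ has $d=c_0\mu\theta^2$ and the cutoff
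\[
\one_\kappa(\hat\eta_b)\,(\varphi_\kappa^+-\varphi_\kappa)(\hat\eta_a),\qquad\text{or}\qquad\one_\kappa(\hat\eta_b)\,\varphi_\kappa^+(\hat\eta_a)\quad\text{if $\kappa$ is terminal.}
\]
These cutoffs telescope to one almost everywhere.

A block is \emph{wide} if it is elliptic or of the first generation, and \emph{narrow} otherwise. A narrow block that is not terminal is \emph{separated}. We always have $\mu\theta\gtrsim\mm$. On a narrow block all three directions lie within $O(\theta)$ of $e_\kappa$. On a separated block $\angle(\eta_a,\eta_b)\sim\theta$, so by the law of sines the three directions are at mutual distances $\gtrsim\theta/R$.

A block is \emph{resonant} if it is terminal, $c=0$, $m\ge2M$ and $R\le R_0$. Let $\Lambda_\kk^{\rm res}$ be the sum of the resonant blocks. By \eqref{Omega}, on every other block
\begin{equation}\label{mod}
10d\le|\Omega|\lesssim d .
\end{equation}
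For such a block put
\begin{gather*}
B_{\sigma,b}=(1-Q_d)\NN_{\sigma,b}(u_a,u_c),\qquad B_{\sigma,c}=(1-Q_d)\NN_{\sigma,c}(u_a,Q_du_b),\\
B_{\sigma,a}=\NN_{\sigma,a}(Q_du_b,Q_du_c)=(1-Q_d)\NN_{\sigma,a}(Q_du_b,Q_du_c),
\end{gather*}
where the last equality follows from \eqref{mod}. Let $B_{\kk,j}$ be the sum of the $B_{\sigma,j}$ over all signs and all nonresonant blocks. It is a bilinear function of the two arguments other than $u_j$, and
\begin{equation}\label{split}
\Lambda_\kk(u_0,u_1,u_2)=\Lambda_\kk^{\rm res}(u_0,u_1,u_2)+\sum_{j=0}^2\langle u_j,B_{\kk,j}\rangle .
\end{equation}
We call the pair $(\sigma,j)$ \emph{exceptional} if $\sigma$ is hyperbolic and $j=a\ne0$. These are the High $\times$ High interactions with Dirac output from the introduction.

\begin{lemma}[Block estimates]\label{block}
Let $\sigma$ be nonresonant and let $u,v$ be step functions. Then
\begin{align}
\|\NN_{\sigma,j}(u,v)(t)\|&\lesssim dR^{-1/2}\|u(t)\|\|v(t)\|,\label{b1}\\
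\|\NN_{\sigma,j}(u,v)\|_2&\lesssim d^{1/2}[u]_4[v]_4,\label{b2}\\
\|\NN_{\sigma,j}(u,v)\|_2&\lesssim d^{1/2}R^{-1/4}[u]_1[v]_1\quad\text{unless $(\sigma,j)$ is exceptional.}\label{b3}
\end{align}
Suppose that $\sigma$ is separated and that the directions on one leg are confined to $O(1)$ caps of size $2^{-n}\theta$. Then the constant in \eqref{b1} can be replaced by $dR2^{-n}$. If that leg is an input, then also
\begin{equation}\label{b4}
\|\NN_{\sigma,j}(u,v)\|_2\lesssim d^{1/2}R\,2^{-n/2}[u]_1[v]_1 .
\end{equation}
\end{lemma}

\begin{proof}
The momentum $\eta_a$ lies in a box of size $\sim\mu\times\mu\theta\times\mu\theta$. Split the legs $b,c$ into translates $\Theta$ of this box. Each tile on one leg interacts with $O(1)$ tiles on the other.

Suppose first that $\sigma$ is hyperbolic. If $a$ is a Dirac leg, then \eqref{null} with $\omega_*=(e_\kappa,0)$ gains $\theta$, because $M\lesssim\mu\theta$, and $E_0\sim\lambda$. If $a=0$, then on a pair of tiles $\omega_1,\omega_2$ lie in a set of diameter $O(\theta/R)$, and $E_0\sim\mu$. For an elliptic block we use only $E_0\gtrsim\mu$. In all cases the coefficient is
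\begin{equation}\label{coef}
O\big((d/\mu\lambda)^{1/2}\big),
\end{equation}
with a further factor $R^{-1/2}$ if $\sigma$ is hyperbolic and $a=0$.

The box has volume $O(\mu^2d)$, so Bernstein's inequality gives \eqref{b1}. A leg with confined directions has volume $O(\lambda^3\theta^24^{-n})$, which gives the constant $dR2^{-n}$.

Let $U$ be the half-wave of a step function $u$, without the factor $E_0^{-1/2}$. Applying Lemma \ref{bil}(i) on each step, we get
\[
\|U\|_{L^4}\lesssim\mu^{1/2}[u]_4\ \text{ on leg }a,\qquad
\Big\|\Big(\sum_\Theta|U_\Theta|^2\Big)^{1/2}\Big\|_{L^4}\lesssim(\mu\lambda)^{1/4}[u]_4\ \text{ on legs }b,c .
\]
For $j=a$, Cauchy-Schwarz in $\Theta$ gives \eqref{b2}. For $j\ne a$, the outputs of different tiles are almost orthogonal, and we get \eqref{b2} with an extra factor $R^{-1/4}$.

In \eqref{b3} and \eqref{b4} it suffices to treat free waves. The only remaining case of \eqref{b3} is that of an elliptic block with $j=a$ and $R\gg1$. There the velocities on a pair of tiles are nearly opposite. Lemma \ref{bil}(ii) then replaces $(\mu\lambda)^{1/2}$ by $\mu$.

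For \eqref{b4} we may assume $2^n\gg R$, by \eqref{b2}, and consider one small cap with centre $e$. Only the directions of the other input at distance $\gtrsim\theta/R$ from $e$ contribute. After splitting that input in two, Lemma \ref{bil}(ii) applies with a vector orthogonal to $e$, with $\vartheta\sim\theta/R$ and $S\sim\lambda^2\theta2^{-n}$. Together with \eqref{coef} this gives \eqref{b4}.
\end{proof}

By \eqref{b1} and Cauchy-Schwarz over the caps, the blocks with a given $d$ contribute $O(d\|u\|_1\|v\|_\infty)$ to $\|B_{\kk,j}(u,v)\|_1$, and symmetrically in $u,v$. So for bounded integrable arguments the series defining $B_{\kk,j}$ converges in $L^1$. This justifies \eqref{split}, and it gives the continuity required in Lemma \ref{V}(i) for all forms below.

The next lemma takes the place of angular regularity.

\begin{lemma}[Angular decomposition]\label{tree}
Fix $\kk$, the signs and a leg, and let $u$ be an $N$-step function on that leg. In each $\Lambda_\sigma$ we can replace $u$ by a sum $\sum_{n\ge0}u_{\sigma,n}$ of Fourier projections of $u$ with the following properties. If $\sigma$ is separated, the directions of $u_{\sigma,n}$ lie in $O(1)$ caps of size $2^{-n}\theta$. Otherwise $u_{\sigma,n}=0$ for $n\ge1$. Uniformly in $n$,
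\begin{equation}\label{treesum}
\sum_\sigma[u_{\sigma,n}]_4^q\lesssim N\log(2N)\quad(q=3,4),\qquad\sum_\sigma[u_{\sigma,n}]_2^3\lesssim N^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_S$ restrict the directions to $S\subset\mathbb S^2$. Then $\nu(S)=[P_Su]_2^2$ is a measure without atoms, of mass at most $N$. For every cap $\kappa$, of any generation, choose a child $\kappa^{(1)}$ of largest measure. Iterate this to define $\kappa^{(n)}$, with $\kappa^{(0)}=\kappa$, and put $L(\kappa)=\kappa\setminus\kappa^{(1)}$. Up to a point, $\kappa$ is the disjoint union of the sets $L(\kappa^{(n)})$.

For $y>0$, the caps of measure at least $y$ form a finite forest with at most $N/y$ leaves. It therefore has at most $N/y$ branching vertices. If $\nu(L(\kappa))\ge3y$, then $\kappa$ is such a vertex.

For separated $\sigma$ let $u_{\sigma,n}=\sum_{\kappa'}P_{L(\kappa'^{(n)})}u$, where $\kappa'$ runs over the $O(1)$ caps of size $\theta$ that cover the directions of $\sigma$. For fixed $n$ the map $\kappa'\mapsto\kappa'^{(n)}$ is injective. Hence
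\[
\#\{\sigma:[u_{\sigma,n}]_2^2\ge y\}\lesssim N/y .
\]
For the other blocks let $u_{\sigma,0}$ be the restriction of $u$ to the directions of $\sigma$. These sets have bounded overlap, so the same count holds. Finally, $[u_{\sigma,n}]_2^2\le N$, and $[g]_4\le\min([g]_2,[g]_2^{1/2})$ for every $N$-step function $g$. Summing over dyadic $y\le N$ gives \eqref{treesum}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Fix $p=2.04$, so that $2<p<80/39$, and let $p'$ be the dual exponent. We first reduce the theorems to three estimates.

\begin{proposition}\label{key}
Let $u,v,u',v'\in V^p\cap L^1$ have $V^p$ norm at most one. For all $j,j'$ and all $w\in V^{p'}$,
\begin{gather}
\sum_\kk|\Lambda_\kk^{\rm res}(u,v,u')|\lesssim1,\label{A}\\
\sum_\kk|\langle w,B_{\kk,j}(u,v)\rangle|\lesssim\|w\|_{V^{p'}},\label{B}\\
\sum_{\kk,\kk'}\big|\big\langle i\p_t^{-1}B_{\kk,j}(u,v),B_{\kk',j'}(u',v')\big\rangle\big|\lesssim1 .\label{C}
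\end{gather}
\end{proposition}

Assume this for the moment, and define
\[
\|w\|_X=\|w\|_{V^p}+\sup_{u,v}\sum_{\kk,j}|\langle w,B_{\kk,j}(u,v)\rangle|,
\]
with $u,v$ as in the proposition. Since $B_{\kk,j}(u,v)\in L^1$, this norm is lower semicontinuous under bounded, pointwise weak convergence. Thus the functions of finite norm that vanish outside $[-T,T)$ form a Banach space $X_T$. By \eqref{B}, $\|w\|_X\lesssim\|w\|_{V^{p'}}$. We claim that, uniformly in $T$, for $u,v\in X_T$,
\begin{equation}\label{bilinear}
\|\mathcal I(u,v)\|_X\lesssim\|u\|_X\|v\|_X,\qquad\mathcal I(u,v)=\one_{[-T,T)}\frac i2\sum_j\int_0^t\NN_j(u,v)\,dt' .
\end{equation}

Let $\|u\|_X=\|v\|_X=1$. Sum $\NN_{\kk,j}(u,v)$ over finitely many $\kk$ and write the result as $B+G$, where $B$ is the corresponding sum of the $B_{\kk,j}(u,v)$. By \eqref{B} and Lemma \ref{V}(iii), $\|\p_t^{-1}B\|_{V^p}\lesssim1$. Together with \eqref{C} this gives $\|i\p_t^{-1}B\|_X\lesssim1$.

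For a step function $g$, \eqref{split} expresses $\langle g,G\rangle$ as the sum of the resonant terms and of terms $\langle u,B_{\kk,l}(g,v)\rangle$ and $\langle v,B_{\kk,l}(g,u)\rangle$, up to the order of the arguments. By \eqref{A} and the definition of $X$, $|\langle g,G\rangle|\lesssim[g]_p$. Hence
\[
\|i\p_t^{-1}G\|_X\lesssim\|\p_t^{-1}G\|_{V^{p'}}\lesssim1 .
\]
Replacing $\p_t^{-1}$ by $\one_{[-T,T)}\int_0^t$ changes $\p_t^{-1}(B+G)$ by a function of $V^1$ norm $O(1)$. As the frequency truncation is removed, the integrals converge in $H^{-2}$ by \eqref{crude}, hence weakly in $\HH$. This proves \eqref{bilinear}. On $[-T,T)$ the limit is weakly continuous and has finite $p$-variation, so it is continuous.

\begin{proof}[Proof of Theorems \ref{main} and \ref{scattering}]
Put $w^{(1)}=\one_{[-T,T)}w_0$ and
\[
w^{(n)}=\sum_{0<k<n}\mathcal I(w^{(k)},w^{(n-k)}).
\]
By \eqref{bilinear}, $w^{(n)}$ is given by an $n$-linear map of norm at most $C^n$. Its value at a time $t\in(-T,T)$ does not depend on $T$. For small $w_0$, the series $w=\sum_nw^{(n)}$ therefore defines a continuous solution of \eqref{duhamel} on $\R$, which lies in $V^p$ and is analytic in $w_0$. The limits $w(\pm\infty)$ exist, are analytic in $w_0$, and equal $w_0+O(\|w_0\|^2)$. With the inverse function theorem this gives Theorem \ref{scattering}.

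The solution map commutes with the spatial translations $\mathsf t_y$. If $w_0\in H^k$ with $k\ge0$ an integer, then $y\mapsto\mathsf t_yw_0$ is $C^k$, and hence so is $y\mapsto\mathsf t_yw$. By the chain rule, the solution map is locally Lipschitz from $H^k$ to $(C\cap L^\infty)(\R;H^k)$. In particular, for small $y$,
\[
\sup_t\|\mathsf t_yw-w\|_{H^k}\le C(w_0)\|\mathsf t_yw_0-w_0\|_{H^k}.
\]
Integrating the square against $|y|^{-3-2(s-k)}$ and using dominated convergence gives persistence of $H^s$ for $k<s<k+1$. Uniqueness in $C(\R;H^2)$ follows from \eqref{crude} and Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Define $w$ and $X_T$ using the masses $M=m=1$. The true masses add a term $\int_0^tA(t')w\,dt'$ to \eqref{duhamel}, with $A(t)$ uniformly bounded on $\HH$. Fix a small constant $\epsilon_1$ and $g\in H^2$. For $\|w_0-g\|<\epsilon_1$, write $w=\one_{[-T,T)}g+u$. By \eqref{crude}, the equation becomes
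\[
u=\one_{[-T,T)}(w_0-g)+\mathcal I(u,u)+\mathcal Lu+f,
\]
where $\mathcal L$ is linear, $\|\mathcal Lu\|_{V^1}\le C(g)T\|u\|_\infty$ and $\|f\|_{V^1}\le C(g)T$. For small $T=T(g)$ the right side is a contraction on a ball of radius $C\epsilon_1$ in $X_T$, and the fixed point is analytic in $w_0$. By uniqueness in this ball, the solution map commutes with small translations. Regularity and uniqueness then follow as above. The balls $\|w_0-g\|<\epsilon_1$ with $g\in H^2$ cover $\HH$.
\end{proof}

We prove \eqref{B} and \eqref{C} in the rest of this section, and \eqref{A} in Section \ref{sec:res}.

\subsection{Summation over the angles}
Fix $\kk$ and $j$. Let $w,u,v$ be $N_0$-, $N_1$- and $N_2$-step functions. For nonresonant $\sigma$ put
\[
x_\sigma=d^{-1/2}\sup\|\NN_{\sigma,j}(\tilde u,\tilde v)\|_2,
\]
where $\tilde u,\tilde v$ range over the time translates of $u,v$. Then $\|B_{\sigma,j}(u,v)\|_2\lesssim d^{1/2}x_\sigma$. Decompose $u$ and $v$ by Lemma \ref{tree}. A geometric mean of \eqref{b2} and \eqref{b4} gives
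\[
x_\sigma\lesssim(RN_1N_2)^\epsilon\sum_{n_1,n_2}2^{-\epsilon(n_1+n_2)/4}[u_{\sigma,n_1}]_4[v_{\sigma,n_2}]_4 .
\]
By \eqref{treesum} and H\"older's inequality,
\begin{equation}\label{xsum}
\|x\|_{\ell^{q/2}}\lesssim R^\epsilon(N_1N_2)^{1/q+\epsilon},\qquad q=3,4 .
\end{equation}

Write $\dot H^{-1/2}$ for $\dot H^{-1/2}(\R;\HH)$. The $B_{\sigma,j}$ with equal $d$ are almost orthogonal in $\HH$, and their time frequencies are at least $d/2$. For modulations $d\le d'$, the $\dot H^{-1/2}$ inner product is thus at most $C/d'$ times the product of the $L^2$ norms. By Schur's test, for every set $\mathcal S$ of nonresonant blocks,
\begin{equation}\label{orth}
\Big\|\sum_{\sigma\in\mathcal S}B_{\sigma,j}(u,v)\Big\|_{\dot H^{-1/2}}^2\lesssim\sum_{\sigma\in\mathcal S}d^{-1}\|B_{\sigma,j}(u,v)\|_2^2\lesssim\sum_{\sigma\in\mathcal S}x_\sigma^2 .
\end{equation}

\begin{proof}[Proof of \eqref{B}]
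In $\langle w,B_{\sigma,j}(u,v)\rangle$, move $1-Q_d$ to $w$ and decompose all three functions by Lemma \ref{tree}. By \eqref{b2} and Lemma \ref{V}(iv) with $q=2$, each term is
\[
\lesssim[w_{\sigma,n_0}]_2[u_{\sigma,n_1}]_4[v_{\sigma,n_2}]_4 .
\]
Using instead $q=1$ and the two forms of \eqref{b1}, we get the same bound multiplied by
\[
N_0\min(R^{-1/2},R2^{-n})\le N_0R^{-1/8}2^{-n/4},\qquad n=\max(n_0,n_1,n_2).
\]
Take a geometric mean and use \eqref{treesum} with the exponents $3,3,3$. For some $\delta=\delta(\epsilon)>0$,
\[
|\langle w,B_{\kk,j}(u,v)\rangle|\lesssim R^{-\delta}N_0^{1/2+\epsilon}(N_1N_2)^{1/3+\epsilon}.
\]
Fix $p'<r_0<2$ and $p<r<3$. Lemma \ref{V}(i) gives the bound $R^{-\delta}\|w\|_{V^{r_0}}\|u\|_{V^r}\|v\|_{V^r}$. The integrability of $w$ is removed by truncation. We apply this bound to the relevant Littlewood-Paley pieces. For fixed frequency ratios, we sum over $\kk$ by Lemma \ref{V}(ii) and H\"older's inequality. The factor $R^{-\delta}$ then sums the ratios.
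\end{proof}

\subsection{High $\times$ High: a cancellation in the second iterate}
We measure free scalar half-waves by $\|\langle D\rangle_m^{1/2}\phi(0)\|_{L^2}$ and free Dirac half-waves by $\|\psi(0)\|_{L^2}$. These norms are invariant under Lorentz transformations and under \eqref{scaling}.

\begin{lemma}\label{cancel}
Let $0\le M,m\lesssim1$. Let the space-time Fourier transform of $K$ range over a bounded set of smooth functions supported in a fixed ball. Let $\phi,\psi,\phi',\psi'$ be free half-waves of norm at most one. Suppose $\phi,\psi$ have opposite signs and momenta of size $\sim R\gg1$. Then
\[
\big\|\phi'\,\psi'^\dagger(D_t+\alpha\cdot D-M\beta)K*(\phi\psi)\big\|_{L^1_{t,x}}\lesssim R^{-1/4}\log R .
\]
\end{lemma}

\begin{proof}
Split the momenta of $\phi$ and $\psi$ into unit cubes. Only pairs of cubes at distance $O(1)$ contribute, so by Cauchy-Schwarz it suffices to treat one pair. Let $e$ be the direction of a point in it. On both cubes,
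\begin{equation}\label{cube}
|\vv-e|\lesssim R^{-1},\qquad1-\vv\cdot e\lesssim R^{-2},\qquad E-\eta\cdot e\lesssim R^{-1}.
\end{equation}
By Lemma \ref{bil}, $\|\phi\|_{L^4}\lesssim R^{-1/4}$ and $\|\phi'\|_{L^4}\lesssim1$.

Split $\psi'$ into $O(\log R)$ pieces with $|\vv'-e|\sim\vartheta$, where $\vartheta\ge C/R$ is dyadic. The last piece contains all smaller values of $|\vv'-e|$. The product of each piece with $\psi$ obeys a bilinear $L^2$ estimate with constant $O(\vartheta^{-1/2})$. For the last piece this is Lemma \ref{bil}(i), since $|\eta+\eta'|\sim E+E'$. For the others it is Lemma \ref{bil}(ii), after splitting according to the largest coordinate of $\vv'-e$. By \eqref{pol}, applying $\pi_-$ to the piece gains $\vartheta^{1/2}$. Therefore, uniformly over space-time translates of $\psi$,
\[
\big\||\psi'||\psi|\big\|_{L^2}\lesssim R^{1/2},\qquad\big\||\pi_-\psi'||\psi|\big\|_{L^2}\lesssim\log R .
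\]

Let $\mathcal P=D_t+\alpha\cdot D-M\beta$. The anticommutation relations give
\[
\mathcal P=\pi_-\mathcal P+\pi_+\mathcal P\pi_-+(D_t+e\cdot D)\pi_+ .
\]
The kernels $K$ and $\mathcal PK$ are integrable. In each term we write out the convolution and apply H\"older's inequality, with $\phi,\phi'$ in $L^4$ and the product of the spinors in $L^2$. The first term is $O(R^{-1/4}\log R)$. By \eqref{pol} and \eqref{cube}, the waves $\pi_-\psi$, $(D_t+e\cdot D)\psi$ and $(D_t+e\cdot D)\phi$ have norm $O(R^{-1})$. So the other two terms are $O(R^{-3/4})$.
\end{proof}

\subsection{The quadrilinear estimate}
We now prove \eqref{C}. Let
\[
\mathcal A(F,F')=\frac1{2\pi}\re\int\tau^{-1}(\hat F(\tau),\hat F'(\tau))_\HH\,d\tau .
\]
This is a bounded symmetric form on $\dot H^{-1/2}$. Let $u,v,u',v'$ be $N_1$-, \dots, $N_4$-step functions, and write $B=B_{\kk,j}(u,v)$ and $B'=B_{\kk',j'}(u',v')$. The series defining $B$ and $B'$ converge in $L^1\cap\dot H^{-1/2}$, so $\langle i\p_t^{-1}B,B'\rangle=\mathcal A(B,B')$. This vanishes unless the two outputs have comparable frequencies and are both scalar or both Dirac.

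By symmetry, assume that the ratio $R$ of $\kk$ is at least that of $\kk'$. By \eqref{xsum} and \eqref{orth},
\begin{equation}\label{lossy}
|\mathcal A(B,B')|\lesssim R^\epsilon(N_1N_2N_3N_4)^{1/4+\epsilon}.
\end{equation}
We will show that, for a fixed $\delta>0$,
\begin{equation}\label{gain}
|\mathcal A(B,B')|\lesssim R^{-\delta}\qquad\text{for $1$-step functions.}
\end{equation}
By multilinearity this gives $R^{-\delta}N_1N_2N_3N_4$ in general. The geometric mean with \eqref{lossy}, with weights $\frac1{10}$ and $\frac9{10}$, is $O(R^{-\delta/20}(N_1N_2N_3N_4)^{1/3})$. Then \eqref{C} follows from Lemma \ref{V}(i),(ii), as in the proof of \eqref{B}.

To prove \eqref{gain}, let $R$ be large, $u=\one_If$ and $v=\one_Jg$. Since $\|B'\|_{\dot H^{-1/2}}\lesssim R^\epsilon$, we may discard any part of $B$ whose $\dot H^{-1/2}$ norm is bounded by a fixed negative power of $R$. If $(\sigma,j)$ is not exceptional, then $x_\sigma\lesssim R^{-1/4}$ by \eqref{b3}. Since $\|x\|_{\ell^{3/2}}\lesssim R^\epsilon$, \eqref{orth} lets us discard all such blocks. So the output is the low frequency leg $a$, it is a Dirac leg, and the two inputs have opposite signs. We fix these two signs but keep both values of $s_a$.

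\emph{Step 1: recombining the two signs.} Regard the cutoffs as functions of the spatial frequencies $\xi_l=s_l\eta_l$. Let $n_\pm$ be the sum of the cutoffs of the narrow blocks with $s_a=\pm1$. On these blocks $\pm\xi_a$ is nearly parallel to both input momenta, so $n_+$ and $n_-$ have disjoint supports. The wide blocks with $s_a=\pm1$ share a modulation $d_1\sim\mu$, and their cutoffs add up to
\[
1-n_\pm=n_\mp+(1-n_+-n_-).
\]
For narrow $\sigma$ let $F_\sigma=\NN_{\sigma,a}(f,g)$. Let $F_\sigma^*$ be the output with the same cutoff and the opposite sign $s_a$. Let $F_0$ be the output with the cutoff $1-n_+-n_-$, summed over both signs. With $\chi_d=(Q_d\one_I)(Q_d\one_J)$, the remaining part of $B$ is
\begin{equation}\label{recombine}
\sum_{\sigma\text{ narrow}}(\chi_dF_\sigma+\chi_{d_1}F_\sigma^*)+\chi_{d_1}F_0 .
\end{equation}
By \eqref{mod} for the wide blocks, the time frequencies of $F_\sigma^*$ and $F_0$ lie between $10d_1$ and $C\mu$ in modulus.

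\emph{Step 2: reduction to few blocks.} Changing $s_a$ affects the proof of Lemma \ref{block} only through the loss of the factor $\theta$ from \eqref{null}. So $\theta F_\sigma^*$ obeys the same bounds as $F_\sigma$. The proof of \eqref{xsum}, with intervals exhausting $\R$, shows that
\[
y_\sigma=d^{-1/2}\|F_\sigma\|_2+\mu^{-1/2}\|F_\sigma^*\|_2\quad\text{satisfies}\quad y_\sigma\lesssim1,\quad\|y\|_{\ell^{3/2}}\lesssim R^\epsilon .
\]
The $F_\sigma^*$ are almost orthogonal in $L^2$. Indeed, the space-time frequencies of $e^{-itH}F_\sigma^*$ are those of the localized product of the inputs. They lie at distance $\sim d$ from one sheet of $\tau^2=|\xi|^2+M^2$, with $\pm\xi$ within an angle $O(\theta)$ of $e_\kappa$. These regions have bounded overlap.

Put $\delta_0=\frac12-\frac1p$. By this orthogonality and \eqref{orth}, the terms of \eqref{recombine} with $y_\sigma\le R^{-\delta_0/2}$ have total $\dot H^{-1/2}$ norm $O(R^{-\delta_0/8+\epsilon})$. We discard them, and $O(R^{3\delta_0/4+\epsilon})$ blocks remain. For each of these, \eqref{b1} gives $\|F_\sigma^*\|_\infty\lesssim(\mu d/R)^{1/2}$. Also $\|\chi_{d_1}-\chi_d\|_{L^2}\lesssim d^{-1/2}$ by Lemma \ref{V}(iv). Hence
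\[
\|(\chi_{d_1}-\chi_d)F_\sigma^*\|_{\dot H^{-1/2}}\lesssim R^{-1/2}.
\]
It therefore suffices to prove
\begin{equation}\label{single}
|\mathcal A(\chi_dF,B')|\lesssim R^{-\delta_0}
\end{equation}
for $F=F_\sigma+F_\sigma^*$, and for $F=F_0$ with $d=d_1$.

In the first case the output carries no half-wave projection. It has the form
\[
F=e^{itH}\beta\,\zeta(D)(\phi\psi),
\]
where $\phi,\psi$ are free half-waves of norm $O(1)$ and opposite signs, with directions within $O(\theta)$ of $e=e_\kappa$. The scalar symbol $\zeta$ is a bump function adapted to a $\mu\times\mu\theta\times\mu\theta$ box with axis $e$. After splitting both inputs into first generation caps, $F_0$ is a sum of $O(1)$ terms of the same form, for which we take $\theta=1$.

\emph{Step 3: replacing $B'$ by the full product.} Let $Y=D_t^{-1}F$. Dividing each of the two components of $F$ by its time frequency, we get $\|Y\|_\infty\lesssim R^{-1/2}$ from \eqref{b1}. From \eqref{b2} and Lemma \ref{V}(iv) we get $\|Y\|_{V^2}\lesssim1$. Since $\chi_d$ has bounded variation, interpolation gives
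\[
\|\chi_dY\|_{V^p}\lesssim R^{-\delta_0}.
\]
Moreover $\chi_dF=D_t(\chi_dY)+i\chi_d'Y$. The last term has time frequencies $\gtrsim d$ and $\|\chi_d'\|_{L^2}\lesssim d^{1/2}$, so it is $O(R^{-1/2})$ in $\dot H^{-1/2}$. We are left with $\langle\chi_dY,B'\rangle$.

Apply \eqref{split} to $\kk'$, with $\chi_dY$ on leg $j'$ and $u',v'$ on the other legs. The functions $u',v'$ are bounded in $V^1$. By \eqref{A} and \eqref{B}, the resonant term and the two other $B$-terms are $O(\|\chi_dY\|_{V^p})$. So $\langle\chi_dY,B'\rangle$ equals the full form $\Lambda_{\kk'}$, evaluated on these three functions, up to $O(R^{-\delta_0})$.

\emph{Step 4: a Lorentz boost.} The spinor attached to $Y$ is $(D_t+H)^{-1}\beta\zeta(D)(\phi\psi)$, and
\[
\beta(\tau+\alpha\cdot\xi+M\beta)^{-1}\beta=\frac{\tau+\alpha\cdot\xi-M\beta}{\tau^2-|\xi|^2-M^2}.
\]
Let $\rho=\mu\theta$. The space-time frequencies of $\zeta(D)(\phi\psi)$ satisfy
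\begin{equation}\label{region}
|\tau+\xi\cdot e|\lesssim\rho\theta,\quad|\tau-\xi\cdot e|\lesssim\rho/\theta,\quad|\xi_\perp|\lesssim\rho,\quad|\tau^2-|\xi|^2-M^2|\sim\rho^2 .
\end{equation}
The last quantity is the product of the values of $|\Omega|$ for the two signs $s_a$. We drop the bounded time cutoffs. Then $|\Lambda_{\kk'}|$ is bounded by $O(1)$ norms of the kind in Lemma \ref{cancel}. The symbol of $K$ is $\zeta(\xi)/(\tau^2-|\xi|^2-M^2)$, multiplied by a Littlewood-Paley cutoff and a smooth cutoff to the region \eqref{region}.

This $L^1$ norm is invariant under Lorentz transformations, because $\beta(D_t+\alpha\cdot D-M\beta)=-i\gamma^\mu\p_\mu-M$. It is also invariant under \eqref{scaling}. Apply the boost that multiplies $\tau\pm\xi\cdot e$ by $\theta^{\mp1}$, and then \eqref{scaling} with $L=\rho$. The symbol of $K$ becomes a bump function at unit scale. The masses become $M/\rho,m/\rho\lesssim1$. Before the transformation, the momenta of $\phi$ and $\psi$ satisfy $E+\eta\cdot e\sim\lambda$ and $E-\eta\cdot e\lesssim\lambda\theta^2$. After it they have size $\sim\lambda\theta/\rho=R$. Lemma \ref{cancel} now gives $|\Lambda_{\kk'}|\lesssim R^{-1/4}\log R$. This proves \eqref{single}, and hence \eqref{C}. \qed

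\section{DKG system with resonant masses}\label{sec:res}

It remains to prove \eqref{A}, so let $m\ge2M>0$. We show that every resonant block satisfies
\begin{equation}\label{res}
|\Lambda_\sigma(u_0,u_1,u_2)|\lesssim(N_0N_1N_2)^{39/80}\qquad\text{for $N_j$-step functions }u_j .
\end{equation}
As $\sigma$ runs over the resonant blocks of all $\kk$, the momenta on each leg lie in sets of bounded overlap. So \eqref{res} implies \eqref{A}, by Lemma \ref{V}(i),(ii) and H\"older's inequality.

\subsection{Reduction to unit scale}
On a resonant block $\eta_0=\eta_1+\eta_2$, $s_1=s_2$, $\mu\sim\lambda$ and $\theta\sim1/\lambda$. With $e=e_\kappa$, write $\eta=y_\perp+\lambda y_3e$ and
\[
h_j(y)=\lambda(E_j-\eta\cdot e)=\frac{m_j^2+|y_\perp|^2}{y_3+E_j/\lambda}.
\]
The graph of $h_j$ lies on the quadric
\begin{equation}\label{quadric}
\lambda^{-2}h^2+2hy_3-|y_\perp|^2=m_j^2 .
\end{equation}
If the block is wide, then $y$ is bounded and $\lambda$ takes finitely many values. If it is narrow, then $y_3\sim1$ and $|y_\perp|\lesssim1$. In that case $h_j$ is smooth in $(y,\lambda^{-2})$ up to $\lambda=\infty$, where it equals $(m_j^2+|y_\perp|^2)/(2y_3)$. The $h_j$ thus range over a compact family of smooth functions with positive definite Hessians, on fixed compact convex sets.

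Rescale time by $\lambda$. The resonance function becomes, up to sign,
\[
\Omega=h_1(y_1)+h_2(y_2)-h_0(y_1+y_2).
\]
The change of variables contributes $\lambda^{3/2}$, and $E_0^{-1/2}\sim\lambda^{-1/2}$. The vectors $\omega_1,\omega_2$ are given by the same function of $y$, with Lipschitz constant $O(1/\lambda)$. Suppose that $y_1,y_2$ are restricted to a set of diameter $O(r)$. By \eqref{null}, $\Lambda_\sigma$ is then $O(r)$ times a bounded number of scalar forms
\[
\mathcal T=\int U_0U_1U_2\,dx\,dt,\qquad U_j=e^{ith_j(D)}g_j(t).
\]
The $g_j$ come from the $u_j$ by rescaling, conjugation and bounded multipliers. In $\mathcal T$ we have replaced $h_0(y)$ by $-h_0(-y)$, so that $\sum y_j=0$ and $\Omega=\sum h_j(y_j)$.

Suppose the $y_j$ lie in cubes of side $O(r)$ on which $|\Omega|\gtrsim r^2$. Then we may insert $1-Q_d$, with $d\sim r^2$, on one of the factors. We estimate that factor in $L^{5/2}_{t,x}$ by Lemma \ref{V}(iv) and Bernstein's inequality. We estimate the other two by the Strichartz estimate in $L^{10/3}_{t,x}$ \cite{Str}. This gives
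\begin{equation}\label{easy}
|\mathcal T|\lesssim r^{-4/5}r^{3/10}\prod_j[g_j]_{5/2}=r^{-1/2}\prod_j[g_j]_{5/2}.
\end{equation}

If $m=2M$, then $\Omega=h_1(y_1)+h_1(y_2)-2h_1(\frac{y_1+y_2}2)\sim|y_1-y_2|^2$. Decompose $\{y_1\ne y_2\}$ into products of cubes of side $r$ at distance $\sim r$. For each $r$, the cubes on each leg have bounded overlap. So \eqref{easy} gives $|\Lambda_\sigma|\lesssim\sum_{r\lesssim1}r^{1/2}\prod N_j^{2/5}$, which proves \eqref{res}.

Now let $m>2M$ and consider a zero of $\Omega$, in the variables before the reflection of leg $0$. The points $(h_j(y_j),y_j)$ for $j=1,2$ add up to the point for $j=0$. The gradient of the quadratic form in \eqref{quadric} is linear, and at these points it is a positive multiple of $(1,-\nabla h_j)$. So $\nabla h_0$ is a proper convex combination of $\nabla h_1$ and $\nabla h_2$. These two differ, since otherwise $y_1=y_2$ and \eqref{quadric} would give $m=2M$. Thus the three gradients are distinct and collinear. The Hessians are definite, so
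\begin{equation}\label{rot}
\left|\det\begin{pmatrix}0&(\nabla h_k-\nabla h_l)^T\\ \nabla h_j-\nabla h_l&\nabla^2h_l\end{pmatrix}\right|\gtrsim1\qquad\text{whenever }j,k\ne l .
\end{equation}
The case $j=k$ is included. By compactness we can split the block into $O(1)$ triples of small cubes, each of one of two kinds. Either $|\Omega|\gtrsim1$ on the triple, and \eqref{easy} applies. Or \eqref{rot} holds with $h_j,h_k,h_l$ evaluated at three independent points near the respective cubes. The next lemma treats the second kind and completes the proof.

\subsection{Transversal three-wave interactions}

\begin{lemma}\label{three}
Let $a_0,a_1,a_2\ge0$ be bump functions on $\R^3$. Let $h_0,h_1,h_2$ be smooth real phases that satisfy \eqref{rot} at all triples of points of $\supp a_j\times\supp a_k\times\supp a_l$. If $U_j=a_j(D)e^{ith_j(D)}g_j$ with $N_j$-step functions $g_j$, then
\[
\Big|\int U_0U_1U_2\,dx\,dt\Big|\lesssim(N_0N_1N_2)^{39/80}.
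\]
The constant is uniform over compact families of phases and bump functions.
\end{lemma}

\begin{proof}
The hypotheses are symmetric in the three legs. In this proof a \emph{free wave} is a $U_j$ with constant $g_j$ of norm at most one.

\emph{Step 1: an oscillatory integral.} Let $j,k\ne l$, let $(\tau,\xi)\in\R^4$, and put
\[
\Phi(y,y')=\tau+h_j(y)+h_k(y')+h_l(\xi-y-y').
\]
Let $A(y,y')$ be a smooth amplitude supported where the three arguments lie in $\supp a_j$, $\supp a_k$ and $\supp a_l$. For $\chi\in C_c^\infty(\R\setminus0)$ and $L>0$, the operator on $L^2(\R^3)$ with kernel
\begin{equation}\label{fio}
A(y,y')\int\chi(s/L)e^{is\Phi(y,y')}ds\qquad\text{has norm }O(L^{-1}).
\end{equation}
This is the classical estimate under nonvanishing rotational curvature \cite[Chapter XI]{Stein}, and we recall the argument. The bound is trivial for $L\le1$ and on the region $|\Phi|\gtrsim1$. Take $\chi_1\in C_c^\infty(1,2)$ with integral one. The kernel equals
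\[
LA\iint e^{iLrr'\Phi}\chi(rr')\,r\chi_1(r)\,dr\,dr' .
\]
Where $\Phi$ is small, \eqref{rot} shows that $rr'\Phi$ has a nondegenerate mixed Hessian in the variables $(r,y),(r',y')\in\R^4$. By H\"ormander's theorem \cite{Hor}, an oscillatory integral operator on $L^2(\R^n)$ with such a phase has norm $O(L^{-n/2})$. With $n=4$ this gives \eqref{fio}.

\emph{Step 2: smooth time cutoffs.} We claim that, for free waves,
\begin{equation}\label{smooth}
\Big|\int\chi(t)U_0U_1U_2\Big|\lesssim\|\hat\chi\|_{L^1}.
\end{equation}
This is an $L^p$ improving bound of the type studied in \cite{Ob}. For sets $S,S'$, push forward the measure $a_0a_1a_2\one_S(y_j)\one_{S'}(y_k)\,dy_j\,dy_k$ by $\Omega$. By \eqref{fio} and the trivial bound $O(L)$ on its kernel, the Littlewood-Paley piece of the image at frequency $L$ is bounded by a constant times
\[
\min\big(L|S||S'|,\ L^{-1}(|S||S'|)^{1/2}\big).
\]
Summing over dyadic $L$, the image has density $O((|S||S'|)^{3/4})$.

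As in \cite{KeT}, decreasing rearrangement gives $|\hat g_j|\le\sum_{n\in\mathbb Z}c_{j,n}2^{-n/2}\one_{S_{j,n}}$, with $|S_{j,n}|\le2^n$ and $\sum_nc_{j,n}^2\lesssim1$. In each triple of sets, apply the density bound to the two with the smallest indices. The left side of \eqref{smooth} is then at most a constant times
\[
\|\hat\chi\|_{L^1}\sum_{n_0,n_1,n_2}2^{-(\max n_j-\min n_j)/4}c_{0,n_0}c_{1,n_1}c_{2,n_2}\lesssim\|\hat\chi\|_{L^1}.
\]

\emph{Step 3: distant times are almost orthogonal.} Let a tilde denote the space-time Fourier transform, and put
\[
X_l(F)(y)=a_l(y)\tilde F(-h_l(y),-y).
\]
For free $U_l$, the integral $\int U_lF$ is a constant times $\int\hat g_lX_l(F)\,dy$. Let $U,U'$ be free waves on a leg $j\ne l$. Let $W,W'$ have bounded time support and norm $O(1)$ in $L^\infty_tL^2_x$. Suppose that $W$ is supported in a time interval $I$, and that $W'$ is supported at distance at least $K|I|$ from $I$, where $K\ge1$. We claim
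\begin{equation}\label{decay}
|(X_l(UW),X_l(U'W'))_{L^2}|\lesssim K^{-1/2}.
\end{equation}
The inner product is a double integral in time. Insert a dyadic partition $\chi((t-t')/L)$. Only $L\gtrsim K|I|$ contribute, and for each $L$ we may restrict $W'$ to times within $O(L)$ of $I$. The piece at scale $L$ is a constant times $\int k_L\,\widetilde{UW}\,\overline{\widetilde{U'W'}}$, where
\[
k_L(\tau,\xi)=a_l(-\xi)^2\int\chi(s/L)e^{is(\tau+h_l(-\xi))}ds .
\]
Let $P(y)=(h_j(y),y)$ and expand both products. Up to a constant, the piece equals
\begin{multline*}
\int_{\R^4}\iint a_j(y)a_j(y')\,k_L\big(Z+P(y)+P(y')\big)\\
\times\Big[\hat g(y)\overline{\tilde W'(Z+P(y))}\Big]\Big[\overline{\hat g'(y')}\tilde W(Z+P(y'))\Big]\,dy\,dy'\,dZ .
\end{multline*}
Apply \eqref{fio} with $k=j$ for each $Z$, and then Cauchy-Schwarz in $Z$. This bounds the piece by
\[
CL^{-1}\|W\|_{L^2_{t,x}}\|W'\|_{L^2_{t,x}}\lesssim(|I|/L)^{1/2}.
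\]
Summing over $L$ proves \eqref{decay}.

\emph{Step 4: sharp time cutoffs.} For free waves and any bounded interval $I$,
\begin{equation}\label{sharp}
\Big|\int\one_IU_0U_1U_2\Big|\lesssim1 .
\end{equation}
To see this, write $\one_I$ as a central bump plus two sequences of dyadic bumps that approach the endpoints. Let $\chi_n$ be one of the sequences. Fix $U_1$ and let $S_n\hat g_2=X_0(U_1\chi_nU_2)$. By \eqref{smooth}, $\|S_n\|\lesssim1$. The transpose of $S_n$ is $\hat g_0\mapsto X_2(U_1\chi_nU_0)$. So \eqref{decay} gives
\[
\|S_n^*S_{n'}\|+\|S_nS_{n'}^*\|\lesssim2^{-|n-n'|/2}.
\]
The Cotlar-Stein lemma now proves \eqref{sharp}.

\emph{Step 5: one free wave.} Let $I_1,\dots,I_N$ be disjoint intervals, numbered by increasing length. Let $Y_k=X_0(\one_{I_k}U_{1,k}U_{2,k})$, with free waves $U_{1,k},U_{2,k}$. Then $\|Y_k\|\lesssim1$ by \eqref{sharp}. For $K\ge1$, only $O(K)$ of the intervals $I_{k'}$ with $k'\ge k$ lie within $K|I_k|$ of $I_k$. By \eqref{decay},
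\[
\sum_{k'\ge k}|(Y_k,Y_{k'})|\lesssim\sum_{n\le N}n^{-1/2}\lesssim N^{1/2}.
\]
Hence $\|\sum_kY_k\|\lesssim N^{3/4}$. We may multiply each $U_{1,k}$ by a unimodular constant, so for free $U_0$ we obtain
\begin{equation}\label{onefree}
\sum_k\Big|\int\one_{I_k}U_0U_{1,k}U_{2,k}\Big|\lesssim N^{3/4}.
\end{equation}

\emph{Step 6: two free waves.} Suppose now that $U_{1,k}=U_1$ for all $k$. By duality and \eqref{onefree}, with the legs $0$ and $1$ exchanged, $\sum_k\|Y_k\|\lesssim N^{3/4}$. Fix $k$ and $K$. The $O(K)$ nearby intervals with $k'\ge k$ contribute $O(K\|Y_k\|)$ to $\sum_{k'\ge k}(Y_k,Y_{k'})$. All the other $k'\ge k$ can be collected into one function $W'=\sum\one_{I_{k'}}U_{2,k'}$. By \eqref{decay}, together they contribute $O(K^{-1/2})$. With $K=N^{1/6}$,
\[
\Big\|\sum_kY_k\Big\|^2\lesssim KN^{3/4}+NK^{-1/2}\lesssim N^{11/12}.
\]
Thus, for free $U_0$ and $U_1$,
\begin{equation}\label{twofree}
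\sum_k\Big|\int\one_{I_k}U_0U_1U_{2,k}\Big|\lesssim N^{11/24}.
\end{equation}

\emph{Step 7: conclusion.} Assume $N_0\le N_1\le N_2$. The common refinement of the three partitions has $O(N_2)$ intervals. Apply \eqref{onefree} on each step of $g_0$ and sum by H\"older's inequality. This gives the bound $N_0^{1/4}N_2^{3/4}$. Next apply \eqref{twofree} on each of the $O(N_1)$ intervals where both $g_0$ and $g_1$ are constant. This gives the bound $N_1^{13/24}N_2^{11/24}$. The geometric mean with weights $\frac1{10}$ and $\frac9{10}$ is $N_0^{1/40}(N_1N_2)^{39/80}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBC} I. Bejenaru, V. Borges, T. Chan. Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D, arXiv:2610.22237.

\bibitem{BH} I. Bejenaru, S. Herr. On global well-posedness and scattering for the massive Dirac-Klein-Gordon system, \textit{J. Eur. Math. Soc.} 19 (2017), 2445--2467.

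\bibitem{Borges} V. Borges. Modified scattering and asymptotic completeness for a massive Dirac-wave system in dimension three, arXiv:2611.18854.

\bibitem{CH1} T. Candy, S. Herr. Transference of bilinear restriction estimates to quadratic variation norms and the Dirac-Klein-Gordon system, \textit{Anal. PDE} 11 (2018), 1171--1240.

\bibitem{CH2} T. Candy, S. Herr. Conditional large initial data scattering results for the Dirac-Klein-Gordon system, \textit{Forum Math. Sigma} 6 (2018), e9; arXiv:1709.09556.

\bibitem{DFS} P. D'Ancona, D. Foschi, S. Selberg. Null structure and almost optimal local regularity for the Dirac-Klein-Gordon system, \textit{J. Eur. Math. Soc.} 9 (2007), 877--899.

\bibitem{FK} D. Foschi, S. Klainerman. Bilinear space-time estimates for homogeneous wave equations, \textit{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000), 211--274.

\bibitem{Gub1} M. Gubinelli. Controlling rough paths, \textit{J. Funct. Anal.} 216 (2004), 86--140.

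\bibitem{Gub2} M. Gubinelli. Rough solutions for the periodic Korteweg-de Vries equation, \textit{Commun. Pure Appl. Anal.} 11 (2012), 709--733.

\bibitem{HHK} M. Hadac, S. Herr, H. Koch. Well-posedness and scattering for the KP-II equation in a critical space, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009), 917--941.

\bibitem{Hor} L. H\"ormander. Oscillatory integrals and multipliers on $FL^p$, \textit{Ark. Mat.} 11 (1973), 1--11.

\bibitem{KeT} M. Keel, T. Tao. Endpoint Strichartz estimates, \textit{Amer. J. Math.} 120 (1998), 955--980.

\bibitem{KlT} S. Klainerman, D. Tataru. On the optimal local regularity for Yang-Mills equations in $\mathbb R^{4+1}$, \textit{J. Amer. Math. Soc.} 12 (1999), 93--116.

\bibitem{KoT} H. Koch, D. Tataru. Dispersive estimates for principally normal pseudodifferential operators, \textit{Comm. Pure Appl. Math.} 58 (2005), 217--284.

\bibitem{Lyons} T. Lyons. Differential equations driven by rough signals, \textit{Rev. Mat. Iberoamericana} 14 (1998), 215--310.

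\bibitem{MS} M. Machedon, J. Sterbenz. Almost optimal local well-posedness for the $(3+1)$-dimensional Maxwell-Klein-Gordon equations, \textit{J. Amer. Math. Soc.} 17 (2004), 297--359.

\bibitem{MVV} A. Moyua, A. Vargas, L. Vega. Restriction theorems and maximal operators related to oscillatory integrals in $\mathbb R^3$, \textit{Duke Math. J.} 96 (1999), 547--574.

\bibitem{Ob} D. Oberlin. Multilinear convolutions defined by measures on spheres, \textit{Trans. Amer. Math. Soc.} 310 (1988), 821--835.

\bibitem{Stein} E. M. Stein. \textit{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Str} R. Strichartz. Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, \textit{Duke Math. J.} 44 (1977), 705--714.

\bibitem{TVV} T. Tao, A. Vargas, L. Vega. A bilinear approach to the restriction and Kakeya conjectures, \textit{J. Amer. Math. Soc.} 11 (1998), 967--1000.

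\bibitem{Wang} X. Wang. On global existence of 3D charge critical Dirac-Klein-Gordon system, \textit{Int. Math. Res. Not.} (2015), 10801--10846; arXiv:1311.6068.

\end{thebibliography}
\end{document}
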